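\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb,mathrsfs}

\title{Fueter maps into hyperk\"ahler quotients\\ and the Arnold conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
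\newcommand{\step}[2]{\medskip\noindent{\bf Step~#1.} {\it #2}\medskip\noindent}

\begin{document}

\maketitle

\begin{abstract}
We prove a version of the hyperk\"ahler Arnold conjecture on the $3$-torus for a large class of curved targets: the ALE spaces, the smooth toric hyperk\"ahler manifolds, and the Nakajima quiver varieties. For these targets the solutions of the Fueter equation can bubble. The Hamiltonian is subject only to a condition at infinity. We show that the perturbed Fueter equation always has a finite energy solution which is smooth outside a closed set of finite length. In the smooth nondegenerate case the number of solutions is at least the sum of the Betti numbers of the target. The solutions are adiabatic limits of generalized Seiberg--Witten monopoles, whose signed count we compute.
\end{abstract}

\section{Introduction}\label{sec:intro}

The subject of this paper is the existence problem for the perturbed Fueter equation with a curved target. Let $M$ be the $3$-torus with a constant frame $v_1,v_2,v_3$. We use linear coordinates $y_1,y_2,y_3$ in which $v_i=\p_i$, and the metric and orientation for which the frame is orthonormal and positive. Let $X$ be a hyperk\"ahler manifold with complex structures $J_1,J_2,J_3=J_1J_2$ and symplectic forms $\om_k=\inner{J_k\cdot}{\cdot}$. Given a smooth function $H:X\times M\to\R$, we look for maps $f:M\to X$ satisfying
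\begin{equation}\label{eq:fueter}
J_1\p_1f+J_2\p_2f+J_3\p_3f=\nabla H(f).
\end{equation}

Hohloch, Noetzel, and Salamon~\cite{HNS} proved that, when $X$ is compact and flat, equation~\eqref{eq:fueter} has a solution for every $H$, and that nondegenerate solutions are at least as numerous as the total Betti number of $X$. This is the hyperk\"ahler Arnold conjecture. They also proposed that their theory should extend to curved targets. The obstacle is the failure of compactness. Solutions of bounded energy can concentrate along curves, where holomorphic spheres split off, and their limits may be singular~\cite{W,BT}. So one does not know how to follow a solution as $H$ grows from small to large. We overcome this obstacle when $X$ is a hyperk\"ahler quotient of a vector space, at the price of admitting singular solutions.

\subsection*{Hyperk\"ahler quotients}

Let $V$ be a Euclidean vector space with orthogonal complex structures $J_1,J_2,J_3=J_1J_2$. Let $G$ be a compact connected Lie group acting on $V$ by linear isometries that commute with the $J_k$. Fix an invariant inner product on the Lie algebra $\g$ and define the moment map $\mu:V\to\g^3$ by
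$$
\inner{\mu_k(x)}{\xi}:=\tfrac12\inner{J_k\xi x}{x},\qquad \xi\in\g.
$$
Fix $\zeta\in\g^3$ with central components. We impose two hypotheses.
\begin{description}
\item[(H1)] $G$ acts freely on the preimage under $\mu$ of a neighborhood of $\zeta$.
\item[(H2)] $V$ has an orthogonal complex structure $I_0$ which commutes with $G$ and with $J_1,J_2,J_3$.
\end{description}
Hypothesis~(H2) holds whenever $V$ is the cotangent bundle of a unitary representation. By~\cite{HKLR} the quotient
$$
X:=P/G,\qquad P:=\mu^{-1}(\zeta),
$$
is a hyperk\"ahler manifold. We assume that it is nonempty. The main examples are the following.
\begin{itemize}
\item All ALE hyperk\"ahler $4$-manifolds of Kronheimer~\cite{K}. The simplest curved one is the Eguchi--Hanson space $T^*\C P^1$.
\item All smooth toric hyperk\"ahler manifolds~\cite{BD}.
\item All Nakajima quiver varieties with generic parameter~\cite{N1}. Among them are the cotangent bundles of partial flag manifolds of type~$A$ and the Hilbert schemes of points in $\C^2$.
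\end{itemize}
In these examples the odd rational cohomology vanishes. Hence the Euler characteristic $\chi(X)$ is positive and equals the sum of the Betti numbers (see Remark~\ref{rmk:examples}).

As $X$ is noncompact in general, we need a condition on $H$ at infinity. Already for $X=\HH$ a nonzero linear Hamiltonian has no solutions. Call $H$ {\it admissible} if it is induced by a smooth $G$-invariant function $\hat H:V\times M\to\R$ such that $\nabla\hat H$ and each of its derivatives is bounded, and
$$
\lim_{|x|\to\infty}\inner{\nabla\hat H(x,y)}{x}=+\infty
$$
uniformly in $y$. For instance, $H=\lambda\sqrt{1+|x|^2}+h$ is admissible for every $\lambda>0$ and every compactly supported smooth function $h:X\times M\to\R$. No smallness is required.

\subsection*{Generalized solutions}

A {\it generalized solution} of~\eqref{eq:fueter} is a smooth solution $f:M\setminus\Sigma\to X$, where $\Sigma\subset M$ is a closed set of finite $1$-dimensional Hausdorff measure, such that
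\begin{equation}\label{eq:general}
\int_M|df|^2\le\int_M|\nabla H(f)|^2,\qquad
\int_M\inner{\nabla H(f)}{\p_if}=0\quad(i=1,2,3).
\end{equation}
Two generalized solutions are identified if they agree almost everywhere. We call $f$ {\it smooth} if it extends smoothly to $M$. A smooth map $f$ is {\it exact} if the three forms $f^*\om_k$ are exact. Every smooth exact solution, and in particular every contractible one, satisfies~\eqref{eq:general} with equality (Lemma~\ref{le:periods}). As in~\cite{HNS}, a smooth solution is {\it nondegenerate} if the operator
\begin{equation}\label{eq:hess}
\xi\mapsto J_1\nabla_1\xi+J_2\nabla_2\xi+J_3\nabla_3\xi-\nabla_\xi\nabla H(f)
\end{equation}
on vector fields along $f$ has trivial kernel.

\medskip\noindent{\bf Theorem~A.}
{\it Let $X$ be an ALE space, a smooth toric hyperk\"ahler manifold, or a quiver variety with generic parameter. More generally, let $X$ be any quotient that satisfies (H1) and (H2) and has $\chi(X)\ne0$. Then, for every constant frame on the $3$-torus and every admissible Hamiltonian $H$, equation~\eqref{eq:fueter} has a generalized solution.

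If all generalized solutions are smooth, exact, and nondegenerate, then there are at least $|\chi(X)|$ of them. In the three families of examples this is the sum of the Betti numbers of $X$. For almost every frame, all smooth generalized solutions are exact.}

\subsection*{The gauged equation}

We replace $f$ by a pair $(\phi,A)$, consisting of a map $\phi:M\to V$ and a connection $A$ on the trivial $G$-bundle over $M$, and study the equations
\begin{equation}\label{eq:gauged}
J_1\nabla_1\phi+J_2\nabla_2\phi+J_3\nabla_3\phi=Y(\phi),\qquad
\eps^2F_A=\mu(\phi)-\zeta.
\end{equation}
Here $\nabla_i=\p_i+A_i$, the curvature is written as a triple $F_A=(F_{23},F_{31},F_{12})$, and $Y$ is an extension to $V$ of the horizontal lift of $\nabla H$. For $\eps=0$ these equations reduce to~\eqref{eq:fueter}. For $\eps>0$ the map $\phi$ may leave the level set $P$, and this resolves both the bubbles and the point singularities. Denote by $\sM_\eps(H)$ the space of solutions of~\eqref{eq:gauged} modulo gauge transformations. Theorem~A is a consequence of the next result.

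\medskip\noindent{\bf Theorem~B.}
{\it Assume (H1) and (H2) and let $H$ be admissible.

\smallskip\noindent{\bf (i)}
For $\eps>0$ sufficiently small, $\sM_\eps(H)$ is compact and its Euler number is $\chi(X)$.

\smallskip\noindent{\bf (ii)}
Every sequence in $\sM_{\eps_\nu}(H)$ with $\eps_\nu\to0$ has a subsequence that converges to a generalized solution of~\eqref{eq:fueter}.

\smallskip\noindent{\bf (iii)}
If two such sequences converge to the same smooth, exact, nondegenerate solution, then for large $\nu$ they coincide and consist of regular points of the moduli space.}

\medskip\noindent
The Euler number is the signed count of solutions after a small perturbation (Section~\ref{sec:moduli}), and convergence is meant as in Theorem~\ref{thm:limit}. Walpuski~\cite{W} asked whether the solutions of the perturbed Fueter equation can be counted, so as to define the Euler characteristic of the conjectural Floer theory. Theorem~B provides such a count for our targets, with singular solutions included (Remark~\ref{rmk:mult}).

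Three features make the proof work. The energy of a solution of~\eqref{eq:gauged} is bounded independently of $\eps$ and obeys a monotonicity formula. An equivariant isoperimetric inequality keeps $\phi$ from escaping to infinity. Finally, we choose $Y$ everywhere orthogonal to the quaternionic span of the $G$-orbits. This gives up the gradient structure of the equations, but it yields a Bochner inequality that is uniform in $\eps$, also for nonabelian $G$.

\subsection*{Relations with earlier work}

The theorem of~\cite{HNS} was extended by Ginzburg--Hein~\cite{GH} and Salamon~\cite{S} to other sources and to degenerate Hamiltonians, always for flat targets. For curved targets the literature is mainly concerned with compactness. Besides Walpuski~\cite{W} and Bellettini--Tian~\cite{BT} we mention Esfahani~\cite{E} and Asselle--Brilleslijper~\cite{AB}, who work without rational curves, and Rzemieniecki~\cite{R}, who shows that bubbling is nongeneric under additional hypotheses on the limit. We know of no earlier existence theorem for arbitrarily large Hamiltonians when the target contains a holomorphic sphere.

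Equations~\eqref{eq:gauged} are generalized Seiberg--Witten equations in the sense of Taubes~\cite{T2}. Their formal relation to Fueter maps into the quotient is due to Haydys~\cite{Ha}, and Salamon~\cite{S} proposed this adiabatic limit in the context of hyperk\"ahler Floer theory. At the singular level $\zeta=0$, compactness and gluing were studied in~\cite{HW,DW}, and counts of solutions in~\cite{D}. The idea of producing solutions of a geometric equation from a nonzero gauge theoretic count goes back to Taubes~\cite{T1}. For symplectic quotients the corresponding limit was analyzed by Gaio--Salamon~\cite{GS}, and vortex equations were applied to Arnold type problems in~\cite{F,X}. Lemma~\ref{le:iso} is a linear relative of the isoperimetric inequalities in~\cite{GS,Z}. Our passage to the limit follows the scheme of Chen--Struwe~\cite{CS} for harmonic maps.

\medskip\noindent{\bf Remark.}
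Our results fall short of the full proposal in~\cite{HNS}. The K3 surface is not a quotient of a finite dimensional vector space, so it is not covered. We do not treat Cartan hypercontact manifolds, where the energy is not bounded a priori. We construct a numerical invariant and not a homology group. We also do not claim that the generalized solutions are smooth for generic $H$, or that the smooth ones are contractible.

\medskip
Section~\ref{sec:gauged} sets up the gauged equation and its energy identity. Section~\ref{sec:compact} contains the a priori estimates. The Euler number is computed in Section~\ref{sec:moduli}, and the limit $\eps\to0$ is carried out in Section~\ref{sec:limit}. The appendix proves two inequalities for the group action and discusses the examples.

\section{The gauged Fueter equation}\label{sec:gauged}

Abbreviate $m:=\mu-\zeta$. For $x\in V$ define linear maps $L_x:\g\to V$, $N_x:\g^3\to V$, and $Q_x:\g\oplus\g^3\to V$ by
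$$
L_x\xi:=\xi x,\qquad N_xa:=\sum_kJ_ka_kx,\qquad Q_x(\xi,a):=L_x\xi+N_xa.
$$
Then $d\mu(x)=N_x^*$ and $Q_x^*x=(0,2\mu(x))$, and $\im Q_x$ is invariant under the $J_k$. By Lemma~\ref{le:free} there are constants $\delta,c>0$ such that
\begin{equation}\label{eq:free}
|m(x)|\le\delta\quad\implies\quad
x\text{ has trivial stabilizer and }|Q_xb|\ge c|b|\text{ for all }b.
\end{equation}
For such $x$ let $\Pi_x$ be the orthogonal projection onto the {\bf horizontal space} $(\im Q_x)^\perp$. If $x\in P$, this space is the tangent space of $X$ at $[x]$, with its metric and complex structures.

Throughout, $\|\cdot\|$ is the $L^2$ norm on $M$. The letter $C$ denotes constants that may depend on the quotient, the frame, and the Hamiltonian, but never on $\eps$ or on the solution.

\subsection*{Perturbations}

Fix a smooth function $\beta:[0,\infty)\to[0,1]$ that equals $1$ on $[0,\delta/2]$ and is supported in $[0,\delta)$. For an admissible Hamiltonian with extension $\hat H$ define
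$$
Y(x,y):=\beta(|m(x)|)\,\Pi_x\nabla\hat H(x,y).
$$
This vector field is $G$-equivariant, and along $P$ it is the horizontal lift of $\nabla H$.

\begin{lemma}\label{le:Y}
{\bf (i)} $Y$ is bounded and $Q_x^*Y(x,y)=0$ for all $x$ and $y$.

\smallskip\noindent{\bf (ii)} Every derivative of $Y$ is bounded by a polynomial in $|x|$.

\smallskip\noindent{\bf (iii)} $\inner{Y(x,y)}{x}$ is bounded below, and tends to $+\infty$ uniformly as $|x|\to\infty$ with $|m(x)|\le\delta/2$.
\end{lemma}

\begin{proof}
Assertion~(i) holds by definition. Assertion~(ii) follows from the formula $\Pi_x=1-Q_x(Q_x^*Q_x)^{-1}Q_x^*$, because the inverse is bounded by~\eqref{eq:free}. For $|m(x)|\le\delta$ we have
$$
|x-\Pi_xx|\le c^{-1}|Q_x^*x|=2c^{-1}|\mu(x)|\le C.
$$
So $\inner{\Pi_x\nabla\hat H}{x}$ differs from $\inner{\nabla\hat H}{x}$ by a bounded function, which gives~(iii).
\end{proof}

\subsection*{The energy identity}

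We write $[\nabla_i,\nabla_j]=F_{ij}$ and $F_k:=F_{ij}$ for cyclic $i,j,k$, so that $F=F_A=(F_1,F_2,F_3)$. Put $D_A:=\sum_kJ_k\nabla_k$. For $a:M\to\g^3$ put $\Div_Aa:=\sum_k\nabla_ka_k$ and $(\curl_Aa)_k:=\nabla_ia_j-\nabla_ja_i$. The quaternionic relations give
\begin{equation}\label{eq:DN}
D_A(N_\phi a)=N_\phi\curl_Aa-L_\phi\Div_Aa+\sum_iJ_iN_{\nabla_i\phi}a.
\end{equation}
The {\bf energy density} of a solution of~\eqref{eq:gauged} is
$$
e:=|\nabla_A\phi|^2+2\eps^2|F|^2=|\nabla_A\phi|^2+2\eps^{-2}|m(\phi)|^2.
$$

\begin{lemma}\label{le:energy}
Every smooth solution of~\eqref{eq:gauged} satisfies
\begin{equation}\label{eq:energy}
\int_Me=\int_M|Y(\phi)|^2,\qquad\int_M\inner{Y(\phi)}{\nabla_i\phi}=0\quad(i=1,2,3).
\end{equation}
Moreover, for every $y\in M$ the function
\begin{equation}\label{eq:monotone}
r\mapsto\frac1r\int_{B_r(y)}e+3r^2\sup|Y|^2
\end{equation}
is nondecreasing for $r$ less than the injectivity radius of $M$.
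\end{lemma}

\begin{proof}
Consider the exact $2$-forms
$$
\Omega_k:=d\Bigl(\tfrac12\inner{J_k\phi}{\nabla_A\phi}+\inner{\zeta_k}{A}\Bigr)
$$
and put $T_{kl}:=\Omega_k(\p_i,\p_j)$ for cyclic $l,i,j$. Since $\zeta_k$ is central,
$$
T_{kl}=\inner{J_k\nabla_i\phi}{\nabla_j\phi}-\inner{m_k(\phi)}{F_l}
=\inner{J_k\nabla_i\phi}{\nabla_j\phi}-\eps^2\inner{F_k}{F_l}.
$$
Exactness gives $\sum_l\p_lT_{kl}=0$ and $\int_MT_{kl}=0$. Expanding $|D_A\phi|^2$ and $\inner{D_A\phi}{\nabla_1\phi}$ we find
\begin{equation}\label{eq:T}
2\tr T=|D_A\phi|^2-e,\qquad T_{32}-T_{23}=\inner{D_A\phi}{\nabla_1\phi},
\end{equation}
and the cyclic analogues of the second identity. Integration yields~\eqref{eq:energy}.

If $n,n',n''$ is a positive orthonormal basis of $\R^3$ and $J_n:=\sum n_kJ_k$, then
$$
T(n,n)=\inner{J_n\nabla_{n'}\phi}{\nabla_{n''}\phi}-\eps^2\Bigl|\sum_kn_kF_k\Bigr|^2,
$$
so $|T(n,n)|\le e/2$. Center the coordinates at $y$. The vector field $\sum_{k,l}y_kT_{kl}\p_l$ has divergence $\tr T$. With $n$ the outward unit normal, this gives
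$$
\int_{B_r}e=\int_{B_r}|Y(\phi)|^2-2r\int_{\p B_r}T(n,n)
\le\frac{4\pi}{3}r^3\sup|Y|^2+r\int_{\p B_r}e.
$$
Hence the derivative of~\eqref{eq:monotone} is nonnegative.
\end{proof}

\begin{lemma}\label{le:periods}
A smooth exact solution of~\eqref{eq:fueter} satisfies~\eqref{eq:general} with equality. There is a null set of frames, independent of $H$, outside of which every smooth generalized solution is exact.
\end{lemma}

\begin{proof}
For a smooth solution $f$ put $\Theta_{kl}:=\int_Mdy_l\wedge f^*\om_k$. This matrix vanishes if and only if $f$ is exact. The calculation that led to~\eqref{eq:T} shows that
$$
\int_M|df|^2=\int_M|\nabla H(f)|^2-2\tr\Theta,\qquad
\int_M\inner{\nabla H(f)}{\p_1f}=\Theta_{32}-\Theta_{23},
$$
and similarly for $\p_2$ and $\p_3$. This gives the first assertion. It also shows that $\Theta$ is symmetric for every smooth generalized solution.

Write $dy_l=\sum_aq_{al}\,dt_a$ in terms of the standard coordinates $t_a$ on the torus. Then $\Theta=\pm\Theta'q$, where the matrix $\Theta'$ depends only on the homotopy class of $f$ and not on the frame. There are countably many homotopy classes. For each $\Theta'\ne0$, the matrices $q$ for which $\Theta'q$ is symmetric form a proper linear subspace.
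\end{proof}

\section{Regularity and compactness}\label{sec:compact}

By Lemma~\ref{le:Y}~(iii), the critical set of $\sqrt{1+|x|^2}$ on $X$ is compact. After a compactly supported perturbation we obtain an admissible Hamiltonian $H_0$, independent of $y$, which is a Morse function on $X$. It is proper, bounded below, and has finitely many critical points. Hence
\begin{equation}\label{eq:morse}
\sum_{dH_0(x)=0}(-1)^{\ind(x)}=\chi(X).
\end{equation}
Fix an admissible Hamiltonian $H$. For $0\le\tau\le1$ let $Y_\tau$ be the vector field associated to $(1-\tau)\hat H_0+\tau\hat H$. Lemma~\ref{le:Y} holds uniformly in $\tau$.

\subsection*{A priori estimates}

\begin{theorem}\label{thm:apriori}
There are constants $\eps_0\in(0,1]$, $C$, and $C_p$ for $1\le p<\infty$, such that every smooth solution of~\eqref{eq:gauged} with
\begin{equation}\label{eq:param}
0<\eps\le\eps_0,\qquad Y=sY_\tau,\qquad 0<s\le1,\qquad 0\le\tau\le1
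\end{equation}
satisfies
$$
\int_Me\le Cs^2,\qquad\|\phi\|_{L^p}\le C_p,\qquad\min_M|m(\phi)|\le\delta/2.
$$
\end{theorem}

\begin{proof}
The energy bound follows from~\eqref{eq:energy}. It implies $\|\nabla_A\phi\|\le Cs$ and $\|m(\phi)\|\le C\eps s$. Choose $\eps_0$ so small that the set where $|m(\phi)|>\delta/2$ has at most a quarter of the volume of $M$. By Lemma~\ref{le:iso},
$$
s\int_M\inner{Y_\tau(\phi)}{\phi}=\int_M\inner{D_A\phi}{\phi}\le Cs.
$$
So Lemma~\ref{le:Y}~(iii) provides a constant $R$ such that the set where $|m(\phi)|\le\delta/2$ and $|\phi|>R$ also has at most a quarter of the volume. Thus $|\phi|\le R$ on at least half of $M$. Since $\bigl|d|\phi|\bigr|\le|\nabla_A\phi|$, the Poincar\'e inequality bounds $\|\phi\|$.

By the monotonicity of~\eqref{eq:monotone} we have $\int_{B_r}e\le Cr$ for all balls, and hence $\int_{B_r}\bigl|d|\phi|\bigr|\le Cr^2$. The John--Nirenberg inequality~\cite[Theorem~7.21]{GT} now bounds $|\phi|$ in every $L^p$.
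\end{proof}

\subsection*{Compactness for fixed $\eps$}

\begin{theorem}\label{thm:compact}
Let $(\phi_\nu,A_\nu)$ be smooth solutions of~\eqref{eq:gauged} with parameters $(\eps_\nu,s_\nu,\tau_\nu)$ as in~\eqref{eq:param}, and suppose that $\inf_\nu\eps_\nu>0$. Then, after gauge transformations, a subsequence converges in the $C^\infty$ topology.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:apriori} the curvatures $\eps_\nu^{-2}m(\phi_\nu)$ are bounded in $L^4$. We apply Uhlenbeck's weak compactness theorem and the local slice theorem~\cite[Theorems~A and~F]{We}. After passing to a subsequence and changing gauge, the $A_\nu$ are bounded in $W^{1,4}\subset C^0$ and are in Coulomb gauge relative to a fixed smooth connection. The first equation in~\eqref{eq:gauged} then bounds $\phi_\nu$ in $W^{1,4}$. Together with the gauge condition, equations~\eqref{eq:gauged} form an elliptic system of first order whose nonlinear terms contain no derivatives. So a bound in $W^{k,4}$ gives one in $W^{k+1,4}$ for every $k\ge1$, and the theorem follows.
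\end{proof}

The same argument shows that every solution of class $W^{2,2}$ is gauge equivalent to a smooth one.

\subsection*{Estimates that are uniform in $\eps$}

In the rest of this section $Y=Y_1$ and $0<\eps\le\eps_0$. By Lemma~\ref{le:Y} we can fix an integer $n\ge1$ such that the first and second derivatives of $Y$ are bounded by $C(1+|x|^2)^{n/2}$. For a solution of~\eqref{eq:gauged} define
$$
u:=(1+|\phi|^2)^n,\qquad w:=e+u.
$$
Write $\Delta:=\sum_i\p_i\p_i$ and $\Delta_A:=\sum_i\nabla_i\nabla_i$.

\begin{lemma}\label{le:bochner}
There is a constant $C_0>0$, independent of $\eps$, such that $\Delta w\ge-C_0w^2$ for every smooth solution of~\eqref{eq:gauged}.
\end{lemma}

\begin{proof}
Abbreviate $L:=L_\phi$, $N:=N_\phi$, $Q:=Q_\phi$, and $Z:=D_A(Y(\phi))$. We claim that
\begin{equation}\label{eq:second}
\Delta_A\phi=NF-Z,\qquad
\eps^2\nabla_jF=N^*\nabla_j\phi,\qquad
\eps^2\sum_i\nabla_iF_{ij}=L^*\nabla_j\phi.
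\end{equation}
The first identity follows from $D_A^2=-\Delta_A+\sum_kJ_kF_k$, and the second by differentiating $\eps^2F=m(\phi)$. For the third take $j=1$, so that the sum is $\nabla_3F_2-\nabla_2F_3$. For $\xi\in\g$ the second identity gives
$$
\eps^2\inner{\nabla_3F_2-\nabla_2F_3}{\xi}
=\inner{\xi\phi}{J_3\nabla_2\phi-J_2\nabla_3\phi}
=\inner{\xi\phi}{\nabla_1\phi+J_1Y(\phi)}.
$$
The last term drops out because $Q^*Y=0$. This establishes~\eqref{eq:second}.

Commuting derivatives and using~\eqref{eq:second} we obtain
\begin{align*}
\Delta_A\nabla_j\phi
&=\nabla_j\Delta_A\phi+\sum_i\bigl(2F_{ij}\nabla_i\phi+(\nabla_iF_{ij})\phi\bigr)\\
&=\eps^{-2}QQ^*\nabla_j\phi+N_{\nabla_j\phi}F+2\sum_iF_{ij}\nabla_i\phi-\nabla_jZ,\\
\eps^2\Delta_AF&=N^*(NF-Z)+2\sum_i\mu(\nabla_i\phi).
\end{align*}
Since $QQ^*$ is nonnegative, it follows that
\begin{equation}\label{eq:De}
\tfrac12\Delta e\ge|\nabla_A\nabla_A\phi|^2+2|NF|^2-2|NF||Z|-C|F|e-|\nabla_AZ|\sqrt e.
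\end{equation}
Where $|m(\phi)|\le\delta$ we have $|F|\le c^{-1}|NF|$, by~\eqref{eq:free}. Elsewhere $|F|=\eps^{-2}|m(\phi)|\le e/\delta$. So at every point
$$
|F|\le C(|NF|+e).
$$
As $Y$ is equivariant, the chain rule holds for covariant derivatives. By the choice of $n$ it gives
$$
|Z|\le Cw,\qquad|\nabla_AZ|\le C\sqrt w\,\bigl(|\nabla_A\nabla_A\phi|+w\bigr).
$$
Inserting these three inequalities in~\eqref{eq:De} and absorbing, we find $\Delta e\ge|NF|^2-Cw^2$. Finally,
$$
\Delta u\ge2n(1+|\phi|^2)^{n-1}\inner{\phi}{\Delta_A\phi}\ge-Cu\,(|NF|+|Z|)\ge-|NF|^2-Cw^2.
$$
The lemma follows by adding the last two estimates.
\end{proof}

\begin{theorem}\label{thm:small}
There are positive constants $\hbar$, $r_0$, and $C$, independent of $\eps$, such that for every smooth solution of~\eqref{eq:gauged}, every $y\in M$, and $0<r\le r_0$,
$$
\int_{B_r(y)}e\le\hbar r\qquad\implies\qquad\sup_{B_{r/4}(y)}\bigl(e+|\phi|^2\bigr)\le\frac{C}{r^2}.
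$$
\end{theorem}

\begin{proof}
We use the Heinz trick, as in~\cite[Appendix~B]{HNS} and~\cite{W}. Theorem~\ref{thm:apriori} bounds $u$ in $L^3$. Together with the monotonicity of~\eqref{eq:monotone} this gives, for $z\in B_{r/2}(y)$ and $0<\rho\le r/2$,
$$
\frac1\rho\int_{B_\rho(z)}w\le2\hbar+Cr_0=:\theta.
$$
Choose $\hbar$ and $r_0$ so small that $8C_0\theta<1$. Let $z$ be a point where $(r/2-|z-y|)^2w(z)$ attains its maximum over $B_{r/2}(y)$. Put $d:=r/2-|z-y|$ and $W:=w(z)$. On $B_{d/2}(z)$ we have $w\le4W$, and so $\Delta w\ge-16C_0W^2$. For $\rho\le d/2$ the mean value inequality yields
$$
W\le\theta\rho^{-2}+2C_0W^2\rho^2.
$$
This fails for $\rho^2=1/(4C_0W)$. Hence this value of $\rho$ exceeds $d/2$, which means $d^2W<1/C_0$. By the choice of $z$ we get $w\le16/(C_0r^2)$ on $B_{r/4}(y)$.
\end{proof}

\section{Moduli spaces and the Euler number}\label{sec:moduli}

\subsection*{Fredholm theory}

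Let $\sC$ be the space of pairs $(\phi,A)$ of class $W^{2,2}$ with $\min_M|m(\phi)|<\delta$. By Theorem~\ref{thm:apriori} it contains all solutions with parameters as in~\eqref{eq:param}. A gauge transformation that fixes such a pair is parallel and equals the identity at some point. So the gauge group $W^{3,2}(M,G)$ acts freely on $\sC$, and the quotient is a Hilbert manifold (see~\cite[Section~4.2]{DK}). The infinitesimal action and its adjoint are
$$
\ell\xi=(L_\phi\xi,-\nabla_A\xi),\qquad\ell^*(\psi,a)=L_\phi^*\psi+\Div_Aa.
$$
Define
$$
\sS(\phi,A):=\bigl(D_A\phi-Y(\phi),\;m(\phi)-\eps^2F_A\bigr).
$$
We have $\Div_Am(\phi)=-L_\phi^*D_A\phi$, $\Div_AF_A=0$, and $L_\phi^*Y(\phi)=0$. Hence $\ell^*\sS=0$. Thus $\sS$ descends to a smooth section of the Hilbert bundle with fibers $\ker\ell^*\subset W^{1,2}$, and the moduli space is its zero set.

Consider the elliptic operator $\sD(\psi,a_0,a):=(d\sS(\psi,a)+\ell a_0,\,\ell^*(\psi,a))$. With the rows ordered like the variables, it reads
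\begin{equation}\label{eq:D}
\sD\begin{pmatrix}\psi\\a_0\\a\end{pmatrix}=
\begin{pmatrix}
D_A\psi-dY(\phi)\psi+L_\phi a_0+N_\phi a\\
L_\phi^*\psi+\Div_Aa\\
N_\phi^*\psi-\nabla_Aa_0-\eps^2\curl_Aa
\end{pmatrix}.
\end{equation}
At a zero of $\sS$ we have $d\sS\circ\ell=0$ and $\ell^*\circ d\sS=0$. So there $\sD$ is the direct sum of an isomorphism and the vertical differential of the section, which is $d\sS$ restricted to $\ker\ell^*$. It differs from a self-adjoint operator by a term of order zero, so the section is Fredholm of index zero. A solution is called {\bf regular} if $\sD$ is invertible.

Now deform $\sD$ through elliptic operators by scaling to zero the terms that involve $\phi$ and moving $\eps$ to $1$. Identify $(a_0,a)$ with $a_0+\mathbf{i}a_1+\mathbf{j}a_2+\mathbf{k}a_3\in\g\otimes\HH$. The resulting operator is
\begin{equation}\label{eq:complex}
D_A\oplus-(\mathbf{i}\nabla_1+\mathbf{j}\nabla_2+\mathbf{k}\nabla_3).
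\end{equation}
It is complex linear for the complex structure given by $I_0$ on $V$ and by right multiplication with $\mathbf{i}$ on $\g\otimes\HH$. This orients the determinant line of $\sD$. The orientation is gauge invariant and depends continuously on the parameters.

We use the following standard fact~\cite{CMS}. A Fredholm section of index zero, with compact zero set and oriented determinant line, has an integer {\bf Euler number}. It is the signed count of the zeros when they are all regular. It is additive under splittings of the zero set into disjoint compact parts, and it is constant in every oriented one-parameter family of sections whose total zero set is compact.

\subsection*{Computing the Euler number}

\begin{theorem}\label{thm:euler}
For $0<\eps\le\eps_0$ the moduli space $\sM_\eps(H)$ is compact and has Euler number $\chi(X)$.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:compact} gives compactness, and shows that the Euler number is the same for all parameters in~\eqref{eq:param}. So we may fix $\eps$ and take $Y=sY_0$ with $s>0$ as small as we wish. The proof has three steps.

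\step{1}{For $Y=0$ and $x\in P$, the kernel of $\sD$ at the constant solution $(x,0)$ consists of the constant horizontal vectors $\psi$.}
An element of the kernel has $a_0=0$ and satisfies
$$
D_0\psi+N_xa=0,\qquad L_x^*\psi=-\Div a,\qquad N_x^*\psi=\eps^2\curl a.
$$
By~\eqref{eq:DN} and integration by parts,
$$
0=\|D_0\psi+N_xa\|^2=\|d\psi\|^2+\|N_xa\|^2+2\eps^2\|\curl a\|^2+2\|\Div a\|^2.
$$
Thus $a=0$, $\psi$ is constant, and $Q_x^*\psi=0$.

\step{2}{For $s>0$ sufficiently small, the solutions with $Y=sY_0$ are, up to gauge equivalence, the constant pairs $(x,0)$ where $[x]$ is a critical point of $H_0$.}
These pairs are clearly solutions. Conversely, let $(\phi_\nu,A_\nu)$ be solutions with $s_\nu\to0$. By Theorems~\ref{thm:apriori} and~\ref{thm:compact} we may assume that they converge to a solution with $e\equiv0$. For the limit, $\phi$ is parallel and takes values in a single free orbit in $P$. So the limit is gauge equivalent to $(x,0)$ with $x\in P$. Apply gauge transformations such that $(\phi_\nu,A_\nu)$ converges to $(x,0)$ and lies in the slice
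$$
L_x^*(\phi_\nu-x)+\Div A_\nu=0.
$$
This condition and the equations are invariant under translations of $M$. Hence the derivative $\p_j(\phi_\nu,0,A_\nu)$ is annihilated by an operator which converges, in the norm topology of operators $W^{1,2}\to L^2$, to the operator in Step~1. The latter is injective with closed range on functions of mean value zero. So $\p_j(\phi_\nu,A_\nu)=0$ for large $\nu$.

For a constant pair the first equation reads $N_\phi A=sY_0(\phi)$. The two sides are orthogonal, so both vanish. Hence $A=0$, by~\eqref{eq:free}, and then $m(\phi)=0$ and $[\phi]$ is a critical point of $H_0$.

\step{3}{For $s>0$ sufficiently small, each of these solutions is regular and has the sign $(-1)^{\ind([x])}$.}
At $(x,0)$ the deformation from~\eqref{eq:D} to~\eqref{eq:complex} runs through operators with constant coefficients. They preserve the splitting into constants and functions of mean value zero.

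On the second summand both endpoints are invertible; for $\sD$ this follows from Step~1. Choose a linear ordering of the dual lattice, and multiply the Fourier coefficients of positive frequency by $\sqrt{-1}$ and those of negative frequency by $-\sqrt{-1}$. This is a complex structure that commutes with all operators in the deformation. So the second summand contributes the sign $+1$.

On the constants, \eqref{eq:complex} is zero, and the sign is that of the determinant of
$$
\begin{pmatrix}-s\,dY_0(x)&Q_x\\Q_x^*&0\end{pmatrix}.
$$
Differentiating $Q^*Y_0=0$ at the zero $x$ shows that $dY_0(x)$ takes values in the horizontal space. On that space it is the Hessian of $H_0$. So the matrix is block triangular. One diagonal block is $-s$ times the Hessian. The other is symmetric and invertible with $4\dim G$ negative eigenvalues. As $\dim X$ is even, the determinant has the sign $(-1)^{\ind([x])}$.

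\medskip
The theorem now follows from~\eqref{eq:morse}.
\end{proof}

\section{The adiabatic limit}\label{sec:limit}

In this section $Y=Y_1$ is the vector field associated to $H$. We regard $X$ as a subset of the metric space $V/G$, and write $[\phi]:M\to V/G$ for the map induced by $\phi$.

\begin{theorem}\label{thm:limit}
Let $(\phi_\nu,A_\nu)$ be smooth solutions of~\eqref{eq:gauged} with $\eps_\nu\to0$. After passing to a subsequence, there are a closed set $\Sigma\subset M$ of finite length and a generalized solution $f:M\setminus\Sigma\to X$ such that, on every compact subset of $M\setminus\Sigma$, the functions $e_\nu+|\phi_\nu|^2$ are uniformly bounded and $[\phi_\nu]$ converges uniformly to $f$. If $f$ is smooth and exact, then $\Sigma=\emptyset$.
\end{theorem}

\begin{proof}
Pass to a subsequence such that the measures $e_\nu\,dy$ converge weakly to a Radon measure $\sigma$. Define
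$$
\Sigma:=\bigl\{y\in M\;\big|\;\sigma(\overline{B_r(y)})\ge\hbar r\text{ for all }0<r\le r_0\bigr\}.
$$
This set is closed, and by the Vitali covering lemma its length is at most $C\sigma(M)/\hbar$. Each point outside $\Sigma$ is the center of a ball to which Theorem~\ref{thm:small} applies for all large $\nu$. So $e_\nu+|\phi_\nu|^2$ is uniformly bounded on compact subsets of $M\setminus\Sigma$, and there $|m(\phi_\nu)|=O(\eps_\nu)$.

Let $\pi$ be the nearest point projection from an invariant tubular neighborhood of $P$ onto $P$, followed by the quotient map to $X$. At $x\in P$ its differential is $\Pi_x$. On each compact subset of $M\setminus\Sigma$ the map $f_\nu:=\pi\circ\phi_\nu$ is defined for large $\nu$. Since $\pi$ is $G$-invariant, $\p_if_\nu=d\pi(\phi_\nu)\nabla_i\phi_\nu$. As $\Pi_x$ commutes with the $J_k$, we obtain, uniformly on compact sets,
\begin{equation}\label{eq:approx}
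\begin{gathered}
|df_\nu|^2\le e_\nu+o(1),\qquad
\sum_iJ_i\p_if_\nu=\nabla H(f_\nu)+o(1),\\
\inner{Y(\phi_\nu)}{\nabla_i\phi_\nu}=\inner{\nabla H(f_\nu)}{\p_if_\nu}+o(1).
\end{gathered}
\end{equation}
By the Arzel\`a--Ascoli theorem a subsequence of $f_\nu$ converges locally uniformly to a locally Lipschitz map $f:M\setminus\Sigma\to X$, and the derivatives converge weakly in $L^2_{\mathrm{loc}}$. So $f$ solves~\eqref{eq:fueter} almost everywhere. It is smooth on $M\setminus\Sigma$ by local elliptic regularity (see~\cite[Theorem~3.1]{HNS}).

The functions $|Y(\phi_\nu)|$ are uniformly bounded and converge almost everywhere to $|\nabla H(f)|$. Hence~\eqref{eq:energy} and~\eqref{eq:approx} give
\begin{equation}\label{eq:sigma}
|df|^2\,dy\le\sigma,\qquad\sigma(M)=\int_M|\nabla H(f)|^2.
\end{equation}
The functions $\inner{Y(\phi_\nu)}{\nabla_i\phi_\nu}$ are bounded in $L^2(M)$ and have integral zero. By~\eqref{eq:approx} their weak limit is $\inner{\nabla H(f)}{\p_if}$. Thus $f$ satisfies~\eqref{eq:general}.

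If $f$ is smooth and exact, then the two measures in~\eqref{eq:sigma} have the same mass, by Lemma~\ref{le:periods}. So $\sigma=|df|^2dy$ has bounded density, and $\Sigma$ is empty.
\end{proof}

\begin{theorem}\label{thm:unique}
Let $f$ be a smooth, exact, nondegenerate solution of~\eqref{eq:fueter}. Let $(\phi_\nu,A_\nu)$ and $(\phi_\nu',A_\nu')$ be solutions of~\eqref{eq:gauged}, with the same $\eps_\nu\to0$, which both converge to $f$ as in Theorem~\ref{thm:limit}. Then, for large $\nu$, they are regular and gauge equivalent.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:limit} the convergence is uniform on $M$, and $\phi_\nu$ and $\nabla_{A_\nu}\phi_\nu$ are uniformly bounded. The same holds for the second sequence.

\step{1}{There is a smooth lift $\phi_0:M\to P$ of $f$ such that, after gauge transformations,
$$
L_{\phi_0}^*\phi_\nu=0,\qquad\sup_\nu\sup_M\bigl(|d\phi_\nu|+|A_\nu|\bigr)<\infty,\qquad\sup_M|\phi_\nu-\phi_0|\to0.
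$$
Moreover, $A_\nu$ converges weakly in $L^2$ to the connection $A_0$ for which $\nabla_{A_0}\phi_0$ is horizontal. The same holds for the second sequence.}
For large $\nu$ the map $\pi\circ\phi_\nu$ is homotopic to $f$ and has a lift to $P$. So $f$ has a smooth lift $\phi_0$. The point $\phi_\nu(y)$ is close to the free orbit through $\phi_0(y)$. Hence there is a smooth gauge transformation after which $\phi_\nu-\phi_0$ is uniformly small and orthogonal to $\g\phi_0$. Since $L_{\phi_0}^*\phi_0=0$, this means $L_{\phi_0}^*\phi_\nu=0$. Differentiating this identity we obtain
$$
L_{\phi_0}^*L_{\phi_\nu}A_{\nu,i}=L_{\phi_0}^*\nabla_i\phi_\nu+L_{\p_i\phi_0}^*\phi_\nu.
$$
The right hand side is bounded and $L_{\phi_0}^*L_{\phi_\nu}$ is uniformly invertible. So $A_\nu$ is bounded, and then so is $d\phi_\nu$. Every weak limit $A$ of $A_\nu$ satisfies $D_A\phi_0=Y(\phi_0)$. So does $A_0$, because $f$ solves~\eqref{eq:fueter}. Since $N_{\phi_0}$ is injective, $A=A_0$.

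\step{2}{If the theorem fails, then along a subsequence there are nonzero smooth pairs $(\psi,a)=(\psi_\nu,a_\nu)$ such that
\begin{equation}\label{eq:linear}
D_{\bar A}\psi+N_{\bar\phi}a=S\psi,\qquad
N_{\bar\phi}^*\psi=\eps_\nu^2\curl_{\bar A}a,\qquad
L_{\phi_0}^*\psi=0.
\end{equation}
Here $(\bar\phi,\bar A)=(\bar\phi_\nu,\bar A_\nu)$ has the properties listed in Step~1, and $S=S_\nu$ converges uniformly to $dY(\phi_0)$.}
Suppose first that the two solutions are inequivalent. Let $(\psi,a)$ be their difference and $(\bar\phi,\bar A)$ their average, and put $S:=\int_0^1dY(\phi_\nu+t\psi)\,dt$. All terms in~\eqref{eq:gauged} other than $Y$ are polynomials of degree at most two. So subtracting the equations gives~\eqref{eq:linear}.

Suppose instead that $(\phi_\nu,A_\nu)$ is not regular. Then the kernel of $d\sS$ contains a smooth element that is not in the image of $\ell$. After adding an element of that image we have $L_{\phi_0}^*\psi=0$. So~\eqref{eq:linear} holds with $(\bar\phi,\bar A):=(\phi_\nu,A_\nu)$ and $S:=dY(\phi_\nu)$.

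\step{3}{For large $\nu$, every solution of~\eqref{eq:linear} satisfies $\|d\psi\|+\|a\|\le C\|\psi\|$.}
Take the $L^2$ norm of the first equation, integrate by parts, and use~\eqref{eq:DN} and the second equation. As $\nabla_{\bar A}\bar\phi$ is bounded, this gives
$$
\|D_{\bar A}\psi\|^2+\|N_{\bar\phi}a\|^2+2\eps_\nu^2\|\curl_{\bar A}a\|^2
\le C\|\psi\|\bigl(\|\psi\|+\|a\|\bigr)+2\int_M\inner{L_{\bar\phi}^*\psi}{\Div_{\bar A}a}.
$$
By the third equation, $L_{\bar\phi}^*\psi=L_{\bar\phi-\phi_0}^*\psi$. The map $\bar\phi-\phi_0$ tends to zero uniformly and has bounded derivative. So, after integration by parts, the last term is at most
$$
\bigl(o(1)\|d\psi\|+C\|\psi\|\bigr)\|a\|.
$$
Moreover, $\|d\psi\|=\|D_0\psi\|\le\|D_{\bar A}\psi\|+C\|\psi\|$, where $D_0=\sum_kJ_k\p_k$, and $\|a\|\le C\|N_{\bar\phi}a\|$. The estimate follows.

\step{4}{We derive a contradiction.}
By Step~3 we have $\psi_\nu\ne0$. The equations~\eqref{eq:linear} are linear in $(\psi,a)$, so we may normalize $\|\psi_\nu\|=1$. Pass to a subsequence such that $\psi_\nu\to\psi$ weakly in $W^{1,2}$ and strongly in $L^2$, and $a_\nu\to a$ weakly in $L^2$. Then $\|\psi\|=1$, and $\eps_\nu^2\curl_{\bar A}a_\nu$ tends to zero as a distribution. In the limit
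$$
Q_{\phi_0}^*\psi=0,\qquad D_{A_0}\psi+N_{\phi_0}a=dY(\phi_0)\psi.
$$
So $\psi$ is the horizontal lift of a nonzero vector field $\xi$ along $f$. Apply $\Pi_{\phi_0}$ to the second equation. The term $N_{\phi_0}a$ disappears. By the formulas of Gauss and O'Neill, the horizontal parts of $\nabla_{A_0}\psi$ and $dY(\phi_0)\psi$ are the lifts of $\nabla\xi$ and $\nabla_\xi\nabla H(f)$. Hence $\xi$ lies in the kernel of~\eqref{eq:hess}. This is impossible, because $f$ is nondegenerate.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Parts~(i), (ii), and~(iii) are Theorems~\ref{thm:euler}, \ref{thm:limit}, and~\ref{thm:unique}, respectively.
\end{proof}

\begin{proof}[Proof of Theorem~A]
By Remark~\ref{rmk:examples} the three families of examples satisfy (H1) and (H2), and their Euler characteristic is the sum of their Betti numbers. If $\chi(X)\ne0$, then $\sM_\eps(H)$ is nonempty for every $\eps\le\eps_0$, by Theorem~\ref{thm:euler}. So Theorem~\ref{thm:limit} produces a generalized solution.

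Now assume that all generalized solutions are smooth, exact, and nondegenerate, and suppose that their number $k$ is less than $|\chi(X)|$. By Theorems~\ref{thm:limit} and~\ref{thm:unique}, all points of $\sM_\eps(H)$ are regular when $\eps$ is small. By Theorem~\ref{thm:euler} there are then at least $k+1$ of them. Choose $\eps_\nu\to0$ and $k+1$ distinct points in each $\sM_{\eps_\nu}(H)$. After passing to a subsequence, all $k+1$ sequences converge. Two of them have the same limit, contrary to Theorem~\ref{thm:unique}.

The assertion about almost every frame was proved in Lemma~\ref{le:periods}.
\end{proof}

\begin{remark}\label{rmk:mult}
Suppose only that there are finitely many generalized solutions, smooth or not. Choose disjoint neighborhoods of them in the topology of convergence in measure for maps $M\to V/G$. By Theorem~\ref{thm:limit} these neighborhoods contain $\sM_\eps(H)$ for all small $\eps$. The Euler number $n(f)$ of the part near $f$ is therefore independent of $\eps$ when $\eps$ is small. These multiplicities satisfy
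$$
\sum_fn(f)=\chi(X),
$$
and $|n(f)|\le1$ whenever $f$ is smooth, exact, and nondegenerate.
\end{remark}

\appendix

\section{Hyperk\"ahler quotients}\label{app:quotient}

Fix a maximal torus $T\subset G$, with Lie algebra $\mathfrak{t}$ and distance function $d$. By~(H2), the complex vector space $(V,I_0)$ is an orthogonal sum of weight spaces $V_\alpha$, indexed by finitely many characters $\alpha:T\to S^1$. Each $V_\alpha$ is invariant under the $J_k$. Writing $x=\sum_\alpha x_\alpha$ we have
\begin{equation}\label{eq:weights}
|gx-x|^2=\sum_\alpha|\alpha(g)-1|^2|x_\alpha|^2,\qquad g\in T.
\end{equation}

\begin{lemma}\label{le:free}
There are constants $\delta,c>0$ such that, whenever $|m(x)|\le\delta$, the stabilizer of $x$ is trivial and
$$
|gx-x|\ge c\,d(g,1),\qquad|Q_xb|\ge c|b|
$$
for all $g\in T$ and $b\in\g\oplus\g^3$.
\end{lemma}

\begin{proof}
By~(H1), $G$ acts freely on the set $\{|m|<\delta_0\}$ for some $\delta_0>0$. Let $|m(x)|\le\delta_0/2$ and $1\ne g\in T$. Write $x=x'+x''$, where $x'$ is fixed by $g$ and $x''$ is orthogonal to the fixed space of $g$. The components of $m(x')$ lie in the centralizer $\g^g$ of $g$ in $\g$, and $\g^g$ preserves the splitting. So $m(x')$ is the orthogonal projection of $m(x)-\mu(x'')$ to $(\g^g)^3$. Since $x'$ has a nontrivial stabilizer,
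$$
\delta_0\le|m(x')|\le\delta_0/2+C|x''|^2.
$$
Thus $|x''|$ is bounded below, independently of $x$ and $g$.

It follows that there is a constant $c_1>0$ such that, for each $x$ as above, the characters $\alpha$ with $|x_\alpha|\ge c_1$ have trivial common kernel. They therefore embed $T$ into a product of circles. Only finitely many such embeddings occur, and each is bi-Lipschitz. So~\eqref{eq:weights} gives the first inequality.

Differentiating at $g=1$ and conjugating, we obtain $|\xi x|\ge c|\xi|$ for all $\xi\in\g$. Since $\zeta$ is central,
$$
\inner{J_k\xi x}{\eta x}=\inner{\mu_k(x)}{[\xi,\eta]}=\inner{m_k(x)}{[\xi,\eta]}
$$
for $\xi,\eta\in\g$. Hence $|Q_xb|^2\ge(c^2-C|m(x)|)|b|^2$. It remains to choose $\delta$ small and to decrease $c$.
\end{proof}

\begin{lemma}\label{le:iso}
There is a constant $C$ such that every smooth pair $(\phi,A)$ satisfies
$$
\Bigl|\int_M\inner{\phi}{D_A\phi}\Bigr|\le C\bigl(\|\nabla_A\phi\|^2+\|\nabla_A\phi\|+\|m(\phi)\|\bigr).
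$$
\end{lemma}

\begin{proof}
We first show that, for all $x\in V$ and $g\in G$,
\begin{equation}\label{eq:iso}
|\inner{J_kx}{gx}|\le C\bigl(|gx-x|^2+|gx-x|+|m(x)|\bigr).
\end{equation}
By conjugation we may assume $g\in T$. Define $\dot\alpha:\mathfrak{t}\to\R$ by $\alpha(\exp\eta)=e^{i\dot\alpha(\eta)}$, and put $q_\alpha:=\inner{J_kx_\alpha}{I_0x_\alpha}$. Then $|q_\alpha|\le|x_\alpha|^2$ and
\begin{equation}\label{eq:q}
\inner{J_kx}{gx}=\sum_\alpha\operatorname{Im}\alpha(g)\,q_\alpha,\qquad
-2\inner{\mu_k(x)}{\eta}=\sum_\alpha\dot\alpha(\eta)\,q_\alpha.
\end{equation}
Let $g_0\in T$ and $g=g_0\exp\eta$. For $\eta$ sufficiently small and every $\alpha$ we have
\begin{equation}\label{eq:sine}
|\operatorname{Im}\alpha(g)-\dot\alpha(\eta)|\le C|\alpha(g)-1|^2,
\end{equation}
with $C$ depending on $g_0$. Indeed, if $\alpha(g_0)=1$ this is the Taylor estimate for the sine, and otherwise the right hand side is bounded below. Cover $T$ by finitely many such neighborhoods, using $g_0=1$ for all $g$ close to the identity. Then for every $g\in T$ there is an $\eta\in\mathfrak{t}$ that satisfies~\eqref{eq:sine} and $|\eta|\le C\,d(g,1)$, with a uniform constant. By~\eqref{eq:weights} and~\eqref{eq:q},
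$$
|\inner{J_kx}{gx}|\le C|gx-x|^2+C\bigl(|\zeta|+|m(x)|\bigr)\,d(g,1).
$$
The distance $d(g,1)$ is bounded, and by Lemma~\ref{le:free} it is at most $C(|gx-x|+|m(x)|)$. This gives~\eqref{eq:iso}.

Now restrict $(\phi,A)$ to a closed geodesic of $M$, parametrized by $t\in[0,1]$ from an arbitrary base point. In a parallel trivialization $\phi$ becomes a path from a point $x$ to $gx$, for some $g\in G$. Let $\lambda:=\int_0^1|\nabla_t\phi|\,dt$ be its length. Then
$$
\int_0^1\inner{J_k\phi}{\dot\phi}\,dt=\inner{J_kx}{gx}+\int_0^1\inner{J_k(\phi-x)}{\dot\phi}\,dt.
$$
The last term is at most $\lambda^2$ in absolute value, and $|gx-x|\le\lambda$. Choose the base point where $|m(\phi)|$ is minimal. By~\eqref{eq:iso} we get
$$
\Bigl|\int_0^1\inner{J_k\phi}{\nabla_t\phi}\,dt\Bigr|\le C\Bigl(\lambda^2+\lambda+\int_0^1|m(\phi)|\,dt\Bigr).
$$
Each $\p_k$ is a constant linear combination of the three vectors of a lattice basis. The lemma follows by integrating the last inequality over the closed geodesics in each of these three directions.
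\end{proof}

\begin{remark}\label{rmk:examples}
In all three families of examples $V$ is the cotangent bundle of a unitary representation, so (H2) holds. We verify (H1) and recall the cohomology.

\smallskip\noindent{\bf (i)}
In Kronheimer's construction~\cite{K} of the ALE spaces, $G$ acts freely on $P$ and on $\mu^{-1}(0)\setminus\{0\}$. The points with nontrivial stabilizer form a closed cone. If $x_\nu$ is a sequence in this cone with $m(x_\nu)\to0$, then either $x_\nu$ has a limit point in $P$, or $x_\nu/|x_\nu|$ has a limit point in $\mu^{-1}(0)$. Both are impossible, so (H1) holds. An ALE space is homotopy equivalent to a wedge of $2$-spheres.

\smallskip\noindent{\bf (ii)}
If $G$ is a torus, then $\mu$ maps the fixed space of each $g\in G$ onto a linear subspace of $\g^3$, and only finitely many subspaces occur. So (H1) holds as soon as $G$ acts freely on $P$. The odd cohomology vanishes by~\cite{BD,HS}.

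\smallskip\noindent{\bf (iii)}
For a framed quiver with dimension vector $\mathbf{v}$ we have $G=\prod_jU(\mathbf{v}_j)$, and $\zeta$ is given by one vector $\zeta^j\in\R^3$ for each vertex. Call $\zeta$ {\it generic} if $\sum_j\mathbf{v}_j'\zeta^j\ne0$ for every nonzero integer vector with $0\le\mathbf{v}'\le\mathbf{v}$. Suppose $g\ne1$ fixes $x$, and let $\xi\in\g$ be $\sqrt{-1}$ times the projection onto an eigenspace of $g$ with eigenvalue different from $1$. Then $\xi x=0$, so $\inner{\mu(x)}{\xi}=0$. On the other hand $\inner{\zeta}{\xi}$ is one of the finitely many nonzero sums above. So $|m(x)|$ is bounded below and (H1) holds. The diffeomorphism type of $X$ does not depend on the generic parameter~\cite{N1}, and the odd cohomology vanishes by~\cite[Section~7]{N2} or~\cite[Proposition~2.5]{BPW}.
\end{remark}

\end{document}
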